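\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem*{maina}{Main Theorem 1}
\newtheorem*{mainb}{Main Theorem 2}
\theoremstyle{definition}
\newtheorem{fed}[theorem]{Definition}

\newcommand{\ku}{\Bbbk}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bV}{\mathbb V}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\mt}{\mathsf t}
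\newcommand{\sm}{\mathsf m}
\newcommand{\sw}{\mathsf w}
\newcommand{\sh}{\mathsf h}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\MTM}{MTM}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Cohomology of finite tensor categories]{Finite-dimensional Hopf algebras and finite tensor categories in characteristic zero have finitely generated cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the finite generation conjecture of Etingof and Ostrik in characteristic zero. We also show that the cohomology of a braided finite tensor category vanishes in odd degrees. Hence every first order deformation of a finite-dimensional Hopf algebra comes from an infinitesimal $2$-cocycle and an infinitesimal twist, and in each dimension there are finitely many quasitriangular Hopf algebras up to twist. No assumption is made on the coradical. The proof uses weights on the braid groups to degenerate a ribbon category into a Koszul one.
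\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $\ku$ of characteristic zero. Let $H$ be a finite-dimensional Hopf algebra over $\ku$, with Drinfeld double $D(H)$. Two cohomological problems accompany the classification of such algebras:
\begin{itemize}
\item To decide whether the deformations of $H$ are all produced by $2$-cocycles and twists. To first order, the obstruction lies in $\Ext^3_{D(H)}(\ku,\ku)$.
\item To decide whether the algebra $\Ext^*_H(\ku,\ku)$ and its modules $\Ext^*_H(X,Y)$ are finitely generated.
\end{itemize}
Etingof and Ostrik conjectured that the second property holds for every finite tensor category \cite[Conjecture 2.18]{EO}.

\medbreak

The first problem has been studied one family at a time. Garc\'ia Iglesias and Vay \cite{GV} computed pointed and copointed liftings of Nichols algebras over affine racks, and found that all of them are cocycle deformations of the graded ones. The same holds in diagonal type \cite{AGI}. These results start from a presentation of the Nichols algebra, and in \cite{GV} the computations already exceeded the reach of the computer in some cases.

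In characteristic zero, finite generation is known for small quantum groups \cite{GK}, for large classes of pointed Hopf algebras over abelian groups \cite{MPSW,AAPW}, and for bosonizations of the Nichols algebra of the affine rack with three elements \cite{SV}. In positive characteristic the principal result concerns finite group schemes \cite{FS}. The two problems are linked through the Drinfeld center, which is unchanged by cocycle deformation \cite{NP,AAPW}. The general conjecture has remained open; see \cite{Be} for a recent account.

\medbreak

We write $\rH^*(\cC)=\Ext^*_\cC(\one,\one)$. Our first result settles the conjecture in characteristic zero.

\begin{maina}
Let $\cC$ be a finite tensor category over $\ku$. Then the algebra $\rH^*(\cC)$ is finitely generated, and $\Ext^*_\cC(X,Y)$ is a finitely generated $\rH^*(\cC)$-module for all $X,Y\in\cC$. In particular, this holds for the representations of any finite-dimensional Hopf algebra over $\ku$.
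\end{maina}

The second result concerns deformations.

\begin{mainb}
Let $\cB$ be a braided finite tensor category over $\ku$. Then $\rH^n(\cB)=0$ for every odd $n$. In particular, $\Ext^3_{D(H)}(\ku,\ku)=0$ for every finite-dimensional Hopf algebra $H$ over $\ku$.
\end{mainb}

Thus the first problem has a positive answer to first order. Moreover, there are finitely many quasitriangular Hopf algebras of a given dimension up to twist, see Corollary \ref{cor:def}. We make no claim in positive characteristic.

\medbreak

The main difficulty is that there is no structure theory for general Hopf algebras, and so no model to compare with. We construct one. Both theorems reduce to a ribbon category $\cZ$ generated by a simple projective object. Weights on the braid groups rescale its associator and braiding, and give a family $\cZ_t$. We prove that this family has a limit $\cZ_0$ which is again a finite tensor category, and that $\cZ_0$ is Koszul. The theorems hold for Koszul braided categories by an algebraic argument. As $\cZ_0$ has no odd cohomology, they pass from $\cZ_0$ to $\cZ$. The only transcendental input is the theory of mixed twistor $\mathcal D$-modules of Simpson, Sabbah and Mochizuki \cite{Si,Sa,M1,M2}.

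Several ideas are borrowed. The family $\cZ_t$ is an instance of Drinfeld's action of the Grothendieck--Teichm\"uller group \cite{Dr}. The closest precedent is the work of Godfard \cite{Go}, who used non-abelian Hodge theory to semisimplify the braid group representations of a braided \emph{fusion} category; there the local monodromies are finite and the limit exists at once. Purity as a source of Koszulity comes from \cite{BGS}. For sheaves and weights on configuration spaces attached to Nichols algebras, see \cite{BFS,KS,Ma}. On three occasions we compare $r!$ with an exponential, as in Regev's work on polynomial identities and in \cite{EP}.

\medbreak

Section \ref{sec:pre} collects facts on ribbon categories. In Section \ref{sec:weights} we introduce weights and the family $\cZ_t$. The limit $\cZ_0$ is built in Section \ref{sec:limit} and shown to be Koszul in Section \ref{sec:koszul}. Section \ref{sec:alg}, which is independent of the previous three, treats Koszul braided categories. The main theorems are proved in Section \ref{sec:proofs}. The Appendix derives the properties of weights that we use.

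\section{Preliminaries}\label{sec:pre}

We follow \cite{EGNO} for tensor categories. A finite tensor category is defined over a countable algebraically closed field, and the main theorems are insensitive to extension of scalars. So we may assume $\ku=\C$.

We say that $\cC$ \emph{satisfies} (fg) if the conclusion of Main Theorem 1 holds. By duality it is enough to consider the modules $\Ext^*(\one,L)$, or the modules $\Ext^*(L,\one)$, with $L$ simple. The projective cover of $L$ is $P(L)$. Recall that projective objects are injective and form a tensor ideal, and that a tensor product of nonzero morphisms is nonzero. The length of $X^{\ot r}$ grows at most exponentially in $r$.

\subsection{Ribbon categories}\label{subsec:ribbon}
Let $\cZ$ be a unimodular finite ribbon category with braiding $c$ and twist $\theta$. The twist is quasi-unipotent \cite{Et}. We denote by $N$ the logarithm of its unipotent part. This is a nilpotent endomorphism of the identity functor. We refer to \cite{Ly,GR,SS} for the following facts.

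There is a \emph{modified trace} $\mt$ on endomorphisms of projective objects, unique up to a scalar. It is cyclic and compatible with the partial traces $\ptr$. For $Q$ projective it pairs $\Hom(X,Q)$ and $\Hom(Q,X)$ perfectly.

The coend $\cL$, with maps $\iota_X:X^*\ot X\to\cL$, is a Hopf algebra in $\cZ$ whose structure maps are induced by ribbon diagrams. Morphisms $\cL\ot T\to T$ correspond to endomorphisms of $X\ot T$ natural in $X$. In particular $\Hom(\cL,\one)=\End(\id_\cZ)$, and the double braiding gives an action $\alpha_T:\cL\ot T\to T$. The character $\chi_X:\one\to\cL$ acts through $\alpha$ by the partial trace over $X$ of the double braiding, denoted $\hat\chi_X\in\End(\id_\cZ)$. The map $X\mapsto\hat\chi_X$ is a homomorphism on the Grothendieck algebra. It is injective if $\cZ$ is modular, that is, if the braiding is non-degenerate.

The cointegral $\lambda:\cL\to\one$ acts on a projective object $Q$ by
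\begin{equation}\label{eq:lambda}
\lambda_Q=\textstyle\sum_i x_i\circ x^i,
\end{equation}
where $x_i\in\Hom(\one,Q)$ and $x^i\in\Hom(Q,\one)$ are dual bases for $\mt$. Let $\Lambda:\one\to\cL$ be the integral with $\lambda\Lambda=1$. Define $\phi_X\in\End(\id_\cZ)$ by $(\phi_X)_Q=\ptr_{X^*}\lambda_{Q\ot X^*}$. Then
\begin{equation}\label{eq:phi}
\mt(\phi_X\,x)=\tr\big(x\,|\,\Hom(Q,X)\big)\quad(x\in\End Q),\qquad(\phi_X\ot\id)\Delta\Lambda=\chi_X .
\end{equation}
The first formula follows from \eqref{eq:lambda} and the second is Fourier inversion in $\cL$. Other conventions give $\chi_{X^*}$ there, which makes no difference below.

\begin{lem}\label{lem:V}
\begin{enumerate}
\item If $\cZ$ is modular, there is a simple projective object $V$ on which $\hat\chi_X$ acts by $\FP X$, for all $X$.
\item Let $V$ be simple and projective, with $\mt(\id_V)=1$. Then $\hat\chi_V=\sum_L d_L\phi_L$, where $L$ runs over the simple objects and $d_L$ is the scalar by which $\hat\chi_{P(L)}$ acts on $V$. If all $d_L\ne0$, the image of $\hat\chi_V$ on any projective object is its socle.
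\end{enumerate}
\end{lem}

\begin{proof}
(Compare \cite{GR}.) For $P,Q$ projective and $x\in\End Q$ we have
\[
\mt(\hat\chi_P\,x)=\mt\big(\ptr_Q(c^2_{P,Q}(\id\ot x))\big).
\]
This vanishes for nilpotent $x$, since the partial trace is additive along the filtration by the kernels of the powers of $x$. Hence $\hat\chi_P$ annihilates the radical of the category of projective objects. So it kills the radical of $Q$, and its image lies in the socle.

(a) The character $\FP$ extends to the finite-dimensional commutative algebra $\End(\id_\cZ)$, so it is the evaluation at a simple object $V$. For $P\neq0$ the map $\hat\chi_P$ is invertible on $P(V)$ and kills its radical. Thus $P(V)=V$.

(b) Both sides of the formula are orthogonal to the radical, and by \eqref{eq:phi} they have the same trace on each $P(L)$. The last claim follows.
\end{proof}

\begin{fed}
A pair $(\cZ,V)$ is \emph{admissible} if $\cZ$ is a unimodular finite ribbon category, $V$ is as in Lemma \ref{lem:V} (a), and every simple object is a composition factor of a tensor power of $V$. We normalize $\mt(\id_V)=1$.
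\end{fed}

In Sections \ref{sec:weights}--\ref{sec:koszul} we fix an admissible pair $(\cZ,V)$. The letter $C$ stands for various constants that depend only on this pair.

\section{Weights on braid groups}\label{sec:weights}

\subsection{Graded local systems}
All varieties are smooth and quasi-projective, and all local systems have quasi-unipotent local monodromy. Let $\pi(X)$ be the Tannakian fundamental groupoid of such local systems on $X$; tangential base points \cite{De} are allowed.

Part (a) of the next theorem provides an action $\Theta$ of $\mathbb G_m$ on $\pi(X)$. A local system is \emph{graded} if its fibers carry $\R$-gradings $\sm$ such that $\Theta_s(g)$ acts as $s^{-\sm}gs^{\sm}$, for all paths $g$ and all $s>0$.

\begin{theorem}\label{thm:weights}
\begin{enumerate}
\item There is an algebraic action $\Theta$ of $\mathbb G_m$ on $\pi(X)$, compatible with morphisms of varieties and with nearby cycles. On $\pi(\C^*)$, the map $\Theta_t$ fixes the semisimple part of the generator and multiplies the logarithm of its unipotent part by $t^2$.
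\item A graded local system has a natural increasing \emph{weight filtration} $W$ by graded subsystems. The functor $\gr^W$ is exact, takes semisimple values, and commutes with tensor products and pull-backs. On constant systems $W$ is split by $\sm$. Every local system is a quotient of a $\Z$-graded one with the same simple constituents.
\item If $\bV$ is pure of weight $w$, then on its nearby cycles along a smooth divisor the logarithm $N$ of the unipotent monodromy gives isomorphisms $N^k:\gr^W_{w+k}\to\gr^W_{w-k}$, and all weights lie in $w+\Z$.
\item Let $j:X\to\overline X$ be an open embedding. For graded $\bV$, the $\Theta_s$ act on $H^*(\overline X,j_*\bV)$, naturally and compatibly with connecting maps. Let $\bV$ be pure of weight $0$. Then $H^1$ has weights $\geq1$. If $(\overline X,X,\bV)$ is pulled back along a $\C^*$-bundle over a projective variety, then $H^k$ has weights $\le k+1$.
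\end{enumerate}
\end{theorem}

The proof is in the Appendix. In the situation of (c) we say that $N$ has the \emph{Lefschetz property with center} $w$.

\subsection{The family $\cZ_t$}
Each bracketed permutation of $n$ letters gives a tangential base point of the configuration space $\Conf_n$ of $\C$. The fundamental groupoids on these points form the operad of parenthesized braids, whose algebras are the braided monoidal categories. Its compositions are induced by the nearby cycles at $\epsilon=0$ along the maps
\begin{equation}\label{eq:clusters}
(y,x^{(1)},\dots,x^{(k)},\epsilon)\longmapsto\big(y_i+\epsilon x^{(i)}_l\big)_{i,l},\qquad y\in\Conf_k,\ x^{(i)}\in\Conf_{n_i}.
\end{equation}
The monodromy in $\epsilon$ is the product of the full twists of the $k$ clusters. By Theorem \ref{thm:weights} (a), $\Theta$ acts by automorphisms on the operad $\pi(\Conf_n)$, just as the absolute Galois group acts on the profinite completion \cite{Dr,Ih}.

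Since $\theta$ is quasi-unipotent, $\cZ$ is an algebra over the completed operad. Twisting by $\Theta_t$ gives a new associator and braiding, which are Laurent polynomials in $t$. The abelian category and the functor $\ot$ do not change. We extend scalars to the field
\[
K=\Big\{\textstyle\sum_i a_it^{r_i}: a_i\in\C,\ r_i\in\R,\ r_i\to\infty\Big\},\qquad|t^r|=e^{-r},
\]
and call the result $\cZ_t$. The field $K$ is complete and algebraically closed. Its valuation ring $O$ has residue field $\C$.

Computed with the new associator, the zigzags of the old evaluation and coevaluation are natural endomorphisms equal to the identity at $t=1$. So they are invertible over $K$, and $\cZ_t$ is rigid with the same duality functor. It is ribbon with twist $\theta\exp((t^2-1)N)$. The value of $\hat\chi_X$ on $V$ is a rational function of $t$, regular at $1$, and an algebraic integer. Hence it is constant, and $(\cZ_t,V)$ is admissible.

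\subsection{Norms}
Write $\cZ$ as the category of modules over a basic algebra $A$. A \emph{norm} on an object of $\cZ_t$ is an ultrametric $K$-norm for which $A$ acts by contractions. Morphisms carry the operator norm $|\cdot|$. Tensor product and duality are exact functors defined over $\C$, so they take normed objects to normed objects. The constraints of $\cZ_t$ differ from those of $\cZ$ by $K$-linear combinations of natural transformations defined over $\C$. Therefore
\begin{equation}\label{eq:uniform}
\begin{gathered}
\text{associators, their inverses, evaluations and coevaluations}\\
\text{have norm $\le C$ on all normed objects.}
\end{gathered}
\end{equation}

Put $U=\one\oplus V$. A \emph{word} in $U$, or in $V$, is a bracketed tensor power. The term \emph{braid} includes rebracketings.

\begin{pro}\label{pro:norms}
Each word $Y$ in $U$ or in $V$ has a norm $|v|=|t^{\sh}v|_0$, where $|\cdot|_0$ is the constant norm and $\sh$ is a $\Z$-grading of $Y\in\cZ$, such that:
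\begin{enumerate}
\item braids act in $\cZ_t$ by isometries;
\item the norm of the word $Y\ot Y'$ and the tensor product of the norms of $Y$ and $Y'$ differ by a factor at most $C$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix a base point. On $\Z$-graded local systems, $W$ is a tensor filtration of the fiber functor. So it is split by a cocharacter $\sw$ of $\pi\rtimes\mathbb G_m$. The whole group preserves $W$, so we may choose $\sw$ to commute with $\sm$. Then $\sh=\sm-\sw$ is trivial on constant systems, hence it is a cocharacter of $\pi$. We put $|v|=|t^{\sh}v|_0$ on any local system, in particular on $Y$. This construction is compatible with quotients and tensor products.

By Theorem \ref{thm:weights} (b) we may check (a) and (b) on a graded local system with the same constituents. There $|v|=|t^{-\sw}t^{\sm}v|_0$, and the norm $|t^{-\sw}\cdot|_0$ depends only on the filtration $W$. A path $g$ preserves $W$ and acts in $\cZ_t$ by $t^{-\sm}gt^{\sm}$. This gives (a).

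The tensor product norm in (b) is obtained in the same way from the weight filtration $W'$ of the nearby cycles \eqref{eq:clusters}, with $k=2$ and $y=(0,1)$. On each constituent the logarithm of the monodromy is induced by $N_Y\ot\id+\id\ot N_{Y'}$, whose order of nilpotency is bounded independently of $Y,Y'$. By Theorem \ref{thm:weights} (c) and exactness, $W_{i-C}\subset W'_i\subset W_{i+C}$ for all $i$.
\end{proof}

\section{The limit category}\label{sec:limit}

In this section the objects and morphisms of \S\ref{subsec:ribbon} are those of $\cZ_t$. We remove the constant in Proposition \ref{pro:norms} by taking tensor powers.

\subsection{The spectral norm}

\begin{lem}\label{lem:spectral}
For a morphism $f$ between words in $V$, possibly empty, the limit $\|f\|=\lim_j|f^{\ot j}|^{1/j}$ exists, and $C^{-1}\|f\|^j\le|f^{\ot j}|\le C\|f\|^j$. It is an ultrametric norm, with an orthogonal basis defined over $\C$. Braids have norm $1$, and
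\[
\|f\circ g\|\le\|f\|\,\|g\|,\qquad\|f\ot g\|=\|f\|\,\|g\|.
\]
\end{lem}

\begin{proof}
For tensor product norms, $|f\ot g|=|f||g|$. Indeed, maps of norm $1$ reduce to nonzero morphisms of $\cZ$, whose tensor product is nonzero. For the norms of words the equality thus holds up to a factor $C$. This gives the first assertion.

Each term in the expansion of $(f+g)^{\ot j}$ is carried by braids to some $f^{\ot k}\ot g^{\ot j-k}$, and $(f\ot g)^{\ot j}$ is carried to $f^{\ot j}\ot g^{\ot j}$. The ultrametric inequality and the formulas follow.

The substitutions $t^r\mapsto s^rt^r$, $s>0$, preserve $|\cdot|$ and hence $\|\cdot\|$. If $f=\sum t^rf_r$ is a finite sum with the $f_r$ defined over $\C$, each term is a $\C$-linear combination of transforms of $f$. So $\|f\|=\max\|t^rf_r\|$, and a $\C$-basis adapted to the filtration by $\|\cdot\|$ is orthogonal.
\end{proof}

Let $\cP_O$ be the additive and idempotent completion of the category of words in $V$ and morphisms with $\|f\|\le1$. It is braided, with finite free $O$-modules of morphisms. Let $\cP_0$ be its reduction to $\C$; it is idempotent complete since $O$ is henselian. Let $\cP_0^+$ be the ideal of summands of sums of nonempty words.

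\subsection{The cointegral}

\begin{pro}\label{pro:lambda}
For every word $Y$ in $V$ and every $j$, we have $|\lambda_Y^{\ot j}|\le C$. If $Y$ is nonempty, then $|\mt(f)|\le\|f\|$ for all $f\in\End Y$.
\end{pro}

\begin{proof}
The functor $F_j(X)=X^{\ot j}$ on $\cZ_t$ is monoidal, through the shuffle $F_jX\ot F_jY\to F_j(X\ot Y)$ in which the $X$-strands pass over the $Y$-strands. It is pivotal: the images of the left and right evaluations of $X$ differ from the nested evaluations of $X^{\ot j}$ by the same half twist.

Call $X$ \emph{marked} if every $F_jX$ is given a norm. Through the monoidal structures of the $F_j$, tensor products and duals of marked objects are marked. Call a family of morphisms between marked objects \emph{bounded} if $|F_jf|$ is bounded uniformly in $f$ and $j$. By \eqref{eq:uniform}, inserting bounded families in a fixed planar diagram gives a bounded family.

Words are marked by Proposition \ref{pro:norms}. Applying \eqref{eq:uniform} to the partial trace onto the first letter gives $|\mt(f)|^j\le C|F_jf|$, which is the second assertion.

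The concatenation isomorphisms, braidings and twists of words form bounded families, and so do their inverses. By rotating diagrams, the same holds for braidings and twists that involve duals of words. Consequently the objects
\[
X=U^{\ot n}\ot(U^{\ot n'})^*,\qquad n,n'\ge0,
\]
have bounded braidings and twists. They are closed under tensor products and duals, up to isomorphisms that are bounded in both directions.

Give $F_j\cL$ the quotient seminorm for the maps $F_j(\iota_X)$, with $X$ as above. Some $X$ has a projective generator as a summand, so these maps are jointly onto. The seminorm is a norm, because for fixed $j$ they are bounded uniformly in $X$ for the constant norm on $F_j\cL$. The multiplication, comultiplication, braiding, twist and antipode of $\cL$, the inverses of the last three, and $\alpha_V$ are induced by fixed ribbon diagrams. So they are bounded. The same holds for $\hat\chi_V:\cL\to\one$ and for the coactions $Y\to Y\ot\cL$.

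By \cite[\S3]{BKLT}, the idempotent $\Lambda\lambda\in\End\cL$ is given by a fixed diagram in the structure maps of $\cL$. It is therefore bounded, that is,
\begin{equation}\label{eq:product}
|\Lambda^{\ot j}|\,|\lambda^{\ot j}|\le C .
\end{equation}
On the other hand, Lemma \ref{lem:V} (b) and \eqref{eq:phi} give
\[
(\hat\chi_V\ot\id)\Delta\Lambda=\textstyle\sum_L\FP(P(L))\,\chi_L .
\]
This element acts on $V$ by $\sum_L\FP P(L)\FP L$, which is a nonzero complex number and so has absolute value $1$ in $K$. Hence $1\le C|\Lambda^{\ot j}|$. Now \eqref{eq:product} shows that $\lambda$ is bounded, and so is the family $\lambda_Y$.
\end{proof}

\begin{lem}\label{lem:selfdual}
The category $\cP_O$ is ribbon. The trace $\mt$ reduces to a modified trace on $\cP_0^+$, which pairs $\Hom(X,Q)$ and $\Hom(Q,X)$ perfectly for $X\in\cP_0$, $Q\in\cP_0^+$.
\end{lem}

\begin{proof}
Let $Y$ be a nonempty word and let $z=\sum x_i\ot x^i$ be the element of $\Hom(\one,Y)\ot\Hom(Y,\one)$ appearing in \eqref{eq:lambda}. We claim that $z$ has norm $\le1$ for the tensor product of the spectral norms. By Proposition \ref{pro:lambda} and Lemma \ref{lem:spectral}, the norms of the elements $z^{\ot j}\in\Hom(\one,Y^{\ot j})\ot\Hom(Y^{\ot j},\one)$ are bounded. If the claim fails, a multiple of $z$ reduces to a nonzero element
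\[
\bar z\in D\ot D',\qquad D=\cP_0(\one,Y),\quad D'=\cP_0(Y,\one),
\]
such that $\bar z^{\ot j}$ maps to zero in $\cP_0(\one,Y^{\ot j})\ot\cP_0(Y^{\ot j},\one)$ for large $j$.

Let $\mathfrak k_j$ be the kernel of $D^{\ot j}\to\cP_0(\one,Y^{\ot j})$. It is stable under permutations, since these are realized by braids. So the symmetric parts of the $\mathfrak k_j$ form an ideal of the symmetric algebra of $D$. This ideal contains no power of a nonzero linear form, as $\|\cdot\|$ is multiplicative. Hence its zero set spans $D^*$. For $u$ in the zero set, $u^{\ot j}$ vanishes on $\mathfrak k_j$. The same applies to $D'$. Choosing $u,u'$ in the zero sets with $\bar z(u,u')\ne0$, we get $\bar z(u,u')^j=0$, a contradiction.

Thus both the pairing and its inverse are defined over $O$, and $\mt$ pairs $\cP_O(\one,Y)$ and $\cP_O(Y,\one)$ perfectly. In particular there are a word $Y$ and morphisms $x:\one\to V\ot Y$, $x':V\ot Y\to\one$ of $\cP_O$ with $\mt(xx')=1$. The zigzag on $V$ formed by $x$ and $x'c_{Y,V}$ is $\theta_V^{\pm1}\mt(xx')$, a unit. After rescaling, the other zigzag is an idempotent of $Y$ whose image is dual to $V$. So $\cP_O$ is rigid, hence ribbon. Duality reduces the last assertion to the case $X=\one$.
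\end{proof}

\subsection{The abelian category}

\begin{lem}\label{lem:split}
For every $f:X\to Y$ in $\cP_0$, the morphism $F=f\ot\id_V$ is split, that is, $FgF=F$ for some $g$.
\end{lem}

\begin{proof}
We adapt the counting argument of \cite{EP}. The map $g\mapsto FgF$ is self-adjoint for the trace pairing. If $F$ is not in its image, there is $h:Y\ot V\to X\ot V$ with $FhF=0$ and $\mt(hF)=1$. Let $h^{(r)}:Y^{\ot r}\ot V\to X^{\ot r}\ot V$ be the composite of $r$ copies of $h$, where the $i$-th copy acts on $V$ and the $i$-th strand, brought over the others. For a braid $\beta$ on $r$ strands consider
\[
\mt\big(h^{(r)}\circ(\beta f^{\ot r}\ot\id_V)\big).
\]
For $\beta=1$ this equals $1$, by successive partial traces. If the permutation of $\beta$ is nontrivial, some copy of $h$ lies between two distinct copies of $f$, and the value is $0$. Choose a braid $\tilde\sigma$ over each permutation $\sigma$ and take $\beta=\tilde\tau^{-1}\tilde\sigma$. We see that the $r!$ morphisms $\tilde\sigma f^{\ot r}$ are linearly independent. But the spaces of morphisms of $\cP_0$ have the same dimensions as in $\cZ_t$, and these grow at most exponentially.
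\end{proof}

\begin{pro}\label{pro:Z0}
\begin{enumerate}
\item $\cP_0^+$ is the category of projective objects of a unimodular finite ribbon category $\cZ_0$. The object $V$ is simple, and $\hat\chi_Q$ is nonzero on $V$ for every projective $Q\ne0$.
\item There is an $O$-algebra $\mathcal A$, free of finite rank, whose generic and special fibers have module categories $\cZ\ot K$ and $\cZ_0$. The two unit objects are the fibers of one $\mathcal A$-lattice.
\item The special fiber of $\mathcal A$ is $\R$-graded, and the tensor product of graded objects is graded. For graded $X_i\in\cZ_0$, the space $\Hom(X_0,X_1\ot\dots\ot X_n)$ is a graded local system on $\Conf_n$.
\item The weights of $\bV_n=\Hom_{\cZ_0}(V,V^{\ot n})$ lie in $[-C,C]$ for all $n$.
\end{enumerate}
\end{pro}

\begin{proof}
(a) This is the construction of an abelian envelope from a splitting ideal \cite[\S2]{BEO}. Consider the contravariant linear functors on $\cP_0^+$, with the right exact extension of $\ot$. For $Q\in\cP_0^+$ we have $M\ot Q=M(-\ot Q^*)$, which is exact in $M$, and $\one=\Hom(-,\one)$ is a unit.

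The unit is simple. Indeed, let $x:I\to\one$ be nonzero, with $I\in\cP_0^+$. Then $x\ot\id_V\neq0$ has a section, by Lemma \ref{lem:selfdual} and $\End V=\C$. So $x\ot\id_Q$ has a section for all $Q\in\cP^+_0$, and every morphism $Q\to\one$ factors through $x$.

Let $P$ be a sum of words which is a projective generator of $\cZ$, and let $Q\in\cP_0^+$ be indecomposable. There is a nonzero $f:Q\to P$, since dimensions are as in $\cZ_t$. Let $M$ be its image. By Lemma \ref{lem:split}, $M\ot I$ is a summand of $P\ot I$. It maps onto $M$, hence onto the simple top of $Q$. So $Q$ is a summand of $P\ot I$, and there are finitely many indecomposable objects.

Let $\cZ_0$ be the category of finite-dimensional functors. For $M\in\cZ_0$, the object $I\ot M$ is projective by Lemma \ref{lem:split}. As $I\ot-$ is exact and faithful, $\ot$ is exact. Every object is the cokernel of a map of dualizable objects, so $\cZ_0$ is rigid. The braiding and twist extend. Lemma \ref{lem:selfdual} shows that the top and socle of an indecomposable projective agree. So $\cZ_0$ is unimodular and $V$ is simple. Finally, $\hat\chi_Q$ acts on $V$ by the Frobenius--Perron dimension of a lift of $Q$.

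(b) Enlarge $P$ so that it also generates $\cZ_0$. Take $\mathcal A=\cP_O(P,P)$ and the lattice $\cP_O(P,\one)$.

(c) If $f$ is defined over $\C$ and $\|f\|=e^d$, give the reduction of $t^df$ the degree $\sm=-d$. This grading is compatible with composition and with $\ot$. The substitution $t^r\mapsto s^rt^r$ induces $s^{-\sm}$, and it transforms the action of a braid $g$ into that of $\Theta_s(g)$. This proves (c) for words. The general case follows by naturality.

(d) Both norms $|\cdot|$ and $\|\cdot\|$ on $\Hom_{\cZ_t}(V,V^{\ot n})$ are invariant under braids and substitutions. So each one filters the reduction for the other by graded subsystems. The two filtrations have the same subquotients, up to shifts of the grading which are bounded by Lemma \ref{lem:spectral}. The reduction for $|\cdot|$ is the semisimplification graded by $\sh$, which is pure of weight $0$.
\end{proof}

\section{The limit is Koszul}\label{sec:koszul}

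In this section we work in $\cZ_0$. Its simple and indecomposable projective objects have gradings, unique up to shift.

\subsection{Purity}

\begin{lem}\label{lem:pure}
The simple objects can be graded in such a way that, for $n\ge1$:
\begin{enumerate}
\item $\Hom(L,V^{\ot n})$ is pure of weight $0$;
\item $\Hom(L',L\ot V^{\ot n})$ is pure, of a weight independent of $L'$;
\item if $a$ is maximal with $N^aP(\one)\ne0$, all composition factors of $N^aP(\one)$ appear with the same shift.
\end{enumerate}
\end{lem}

\begin{proof}
Take the nearby cycles \eqref{eq:clusters} of $\bV_{nj}$, with $j$ clusters of $n$ points. Since $V$ is simple and projective, $\bV_j\boxtimes\bV_n^{\boxtimes j}$ is a direct summand on which the logarithm of the monodromy vanishes. By Theorem \ref{thm:weights} (c) and Proposition \ref{pro:Z0} (d), the kernel of this logarithm has weights $\le C$ and its cokernel has weights $\geq-C$. So every weight $w$ of $\bV_n$ satisfies $j|w|\le2C$ whenever $\bV_j\ne0$. This happens for arbitrarily large $j$, and (a) follows for $L=V$.

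Next, let $\Psi$ be an exact functor from graded objects to graded local systems which commutes with shifts. By Morita theory,
\[
\gr^W\Psi(Q)\simeq\textstyle\bigoplus_L\gr^W\Psi(L)\ot\Hom(P(L),Q),
\]
naturally in $Q$. Here $N_Q$ acts on the second factors only. Suppose that it has the Lefschetz property with center $w$ on $\gr^W\Psi(Q)$. If $L$ is a composition factor of $Q$ and $\Psi(L)\ne0$, then $N_Q$ has the Lefschetz property on $\Hom(P(L),Q)$, and $\Psi(L)$ is pure, of a weight determined by $w$, $L$ and $Q$. The same holds for contravariant $\Psi$.

Assume (a) for some $L$ and all $n$. Let $Q\simeq L\ot V^*$ be the graded object representing $\Hom(L,-\ot V)$, and let $\Psi=\Hom(-,V^{\ot n})$. Then $\Psi(Q)$ is the system of nearby cycles of $\Hom(L,V^{\ot n}\ot V)$ as the first $n$ points collide. By Theorem \ref{thm:weights} (c) and the last paragraph, (a) holds for every composition factor of $Q$, suitably shifted. Starting from $V$ we reach all simple objects.

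For $L=V$, we find that $N$ has the Lefschetz property on all the spaces $\Hom(P(L'),Q)$, with a common center. The same then holds for the summand $P(\one)$ of $Q$. So $N^aP(\one)$ lies in the extreme degree, which is (c).

Finally, (b) holds for $L=V$. It passes from $L$ to the composition factors of $Q=L\ot V$: take $\Psi=\Hom(L',-\ot V^{\ot n})$ and let the first two points collide.
\end{proof}

\subsection{The projective cover of the unit}

\begin{lem}\label{lem:detect}
Let $0\to\one\to X\to L\to0$ be a non-split sequence with $L$ simple, and let $\cJ\subset\cL$ be the annihilator of $\one\oplus L$ for the action $\alpha$. Then $\cJ$ acts nontrivially on $X$.
\end{lem}

\begin{proof}
Let $\cE$ be the M\"uger center of $\cZ_0$. For $T\in\cE$, the map $\hat\chi_V$ acts on $P(L')\ot T$ through the first factor. By Lemma \ref{lem:V} (b), its image $L'\ot T$ is semisimple for every simple $L'$. In particular $\cE$ is semisimple.

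Let $F:\cZ_0\boxtimes\cZ_0^{\mathrm{rev}}\to\mathcal D$ be the canonical functor onto its image in the Drinfeld center. It has an exact right adjoint $F'$, and
\[
\FP F'(\one)=\FP(\cZ_0)^2/\FP\mathcal D=\FP\cE
\]
by \cite[Lemma 6.2.4]{EGNO} and the formula $\FP(\cC_1\vee\cC_2)\FP(\cC_1\cap\cC_2)=\FP\cC_1\FP\cC_2$ for tensor subcategories of a braided category \cite[\S4]{S1}. Since $F'(\one)$ contains $\bigoplus_TT^*\boxtimes T$, with $T$ running over the simple objects of $\cE$, the two are equal.

Identify the center with the category of $\cL$-modules. Then $F(Y\boxtimes M)$ is $M\ot Y$, with $\cL$ acting on $M$ by $\alpha$. Put $G=\one\oplus L$ and suppose $\cJ$ kills $X$. Then $X$ is a quotient of $(\cL/\cJ)\ot X\subset G\ot G^*\ot X$. So $F(\one\boxtimes X)$ is a subquotient of some $F(Y\boxtimes G)$. Applying $F'$, we see that $\one\boxtimes X$ is a subquotient of $\bigoplus_T(Y\ot T^*)\boxtimes(G\ot T)$. Hence $X$ is semisimple, a contradiction.
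\end{proof}

\begin{pro}\label{pro:socle}
For $a$ as in Lemma \ref{lem:pure} (c), $N^aP(\one)\simeq\one$.
\end{pro}

\begin{proof}
Otherwise $N^aP(\one)$ contains a graded non-split extension $0\to\one\to X\to L\to0$ with $L$ simple. By Lemma \ref{lem:pure}, each $\Hom(X,V^{\ot n})$ is pure, hence semisimple.

Let $Y$ be a projective generator which is a sum of duals of words. For $M\in\cZ_0$, let $\gamma_i$ be the automorphism of $M\ot Y^{\ot r}$ in which $M$ passes in front of the first $i-1$ strands, circles the $i$-th strand, and returns. Put $a_i=\gamma_i-\id$. These operators vanish for $M=\one$.

For a word $Y'$, duality identifies $\Hom(M\ot Y^{\ot r},Y')$ with a sum of spaces $\Hom(M,V^{\ot n})$. There the $\gamma_i$ act by braids and twists of the target, independently of $M$, because these generate the mapping class group of the punctured sphere. By semisimplicity, a polynomial in the $a_i$ without constant term which vanishes for $M=L$ also vanishes for $M=X$. Let $c_r(M)$ be the dimension of the span of the $a_{\sigma(1)}\cdots a_{\sigma(r)}$, where $\sigma$ runs over all permutations, and let $c_0=1$. We have shown that $c_r(X)\le c_r(L)$.

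We claim that $c_r(X)\geq r\,c_{r-1}(L)$. Suppose that $\sum_ia_ip_i=0$ for $M=X$, where $p_i$ is multilinear in the $a_k$ with $k\neq i$. Fix $i$, and move the $i$-th strand to the far left, behind all the others. The $\gamma_k$ with $k\ne i$ become the operators for $r-1$ strands, while $\gamma_i$ becomes $g\,c_{Y,X}^2\,g^{-1}$ for a product $g$ of these. By naturality in the $i$-th strand, the relation is an equality of morphisms
\[
\cL\ot X\ot Y^{\ot r-1}\to X\ot Y^{\ot r-1}.
\]
Restrict it to $\cJ$. Then $a_i$ is replaced by $g\,\nu\,g^{-1}$, where $\nu:\cJ\ot X\to X$ is the action. By Lemma \ref{lem:detect}, $\nu$ is induced by a nonzero map $\cJ\ot L\to\one$. All monomials in which $a_i$ is not applied last now vanish, since the $a_k$ kill $\one$. The transpose $L\to\cJ^*$ is injective, so $p_i=0$ for $M=L$. This proves the claim.

It follows that $c_r(L)\ge r!$, whereas $\dim\End(L\ot Y^{\ot r})$ grows at most exponentially.
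\end{proof}

\subsection{Weights of extensions}

\begin{theorem}\label{thm:koszul}
The category $\cZ_0$ is the category of modules over a Koszul algebra.
\end{theorem}

\begin{proof}
Let $L\langle w\rangle$ be the shift of $L$ for which $\Hom(L\langle w\rangle,V^{\ot n})$ has weight $-w$. A class in $\Ext^k(L',L)$ has \emph{weight} $w$ if it is a graded extension of $L'\langle w\rangle$ by $L$. We show that $\Ext^k$ has weights $\le k$ and that $\Ext^1$ has weights $\geq1$. Then the basic algebra is generated in degree one over a semisimple algebra. So $\Ext^k$ has weights $\geq k$ as well, and the algebra is Koszul \cite{BGS}. We may assume that $L$ and $L'$ lie in the same block.

\smallbreak\noindent\emph{Step 1: a family of configurations.}
Fix $m\geq k+2$. Choose $n\geq2m$ such that $P(\one)$ is a summand of $I=V^{\ot n}$. By Proposition \ref{pro:socle}, there is a split monomorphism $x:\one\to B:=N^aI$. Choose algebraically independent numbers $0<z_{i1}<\dots<z_{in}<1$, for $1\le i\le m$. To a point $\tau\in\overline X=\C^m\setminus0$ attach the configuration with $L$ at $0$ and copies of $V$ at
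\[
i(\tau_1+\dots+\tau_m)+\tau_iz_{il},\qquad1\le i\le m,\ 1\le l\le n .
\]
The points with a given $i$ form the $i$-th \emph{cluster}. Let $j:X\to\overline X$ be the open set where all points are distinct. On $X$ we have the local system of objects $\mathcal Y=L\ot I^{\ot m}$.

For every $\tau\in\overline X$, some copy of $V$ coincides with no other point. Indeed, choose $i$ with $\tau_i\neq0$. By algebraic independence, any other cluster meets at most two of the $n$ distinct points of the $i$-th cluster, and $L$ meets at most one.

For $M\in\cZ_0$ put $\Phi(M)=\Hom(M,\mathcal Y)$ and
\[
\cF(M)=j_*\,\mathcal Hom(\Phi(L),\Phi(M)).
\]
Near $\tau$ we can write $\mathcal Y\simeq V\ot Y'$, where the local fundamental group $\Gamma$ acts through $Y'$. The stalk of $\cF(M)$ is then $\Hom\big(M,V\ot(\Phi(L)^*\ot Y')^\Gamma\big)$. The target is injective, so $\cF$ is an exact functor. A class $\xi\in\Ext^k(L',L)$ therefore gives a morphism $\cF(L)\to\cF(L')[k]$. Applying it to the identity section of $\cF(L)$ defines
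\[
\kappa:\Ext^k(L',L)\longrightarrow H^k(\overline X,\cF(L')).
\]
By Theorem \ref{thm:weights} (d), $\kappa$ preserves weights.

\smallbreak\noindent\emph{Step 2: $\kappa$ is injective.}
Let $\Sigma\subset\overline X$ be the simplex $\tau_i\geq0$, $\sum\tau_i=1$. Its open faces are indexed by the nonempty sets $S=\{i:\tau_i>0\}$. On such a face the clusters with $i\notin S$ have collapsed separately, and no other points meet. Trivialize $\mathcal Y$ on the interior of $\Sigma$. Let $\mathcal Y_S\subset\mathcal Y$ be obtained by replacing $I$ with $B$ in the positions $i\notin S$. It is the image of $N_S=\prod_{i\notin S}N_i^a$, where $N_i$ is $N$ acting on the $i$-th cluster. It is projective since $S\ne\emptyset$.

Let $\cG(M)$ be the subsheaf of the constant sheaf $\Phi(M)$ on $\Sigma$ with stalk $\Hom(M,\mathcal Y_S)$ on the face $S$. This functor is exact too. Put $u=\id_L\ot x^{\ot m}\in\Phi(L)$. Then $u\in N_S\Phi(L)$ for every face $S$, because $\mathcal Y\to\mathcal Y_S$ splits. A germ $f$ of $\cF(M)$ on that face commutes with the monodromies around $\tau_i=0$, $i\notin S$, and hence with $N_S$. So $f\mapsto f(u)$ is a natural transformation $\cF(M)|_\Sigma\to\cG(M)$.

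The cellular cochain complex of $\cG(M)$ is $\Hom(M,J^\bullet)$, where $J^p=\bigoplus_{|S|=p+1}\mathcal Y_S$. Adding the term $S=\emptyset$ gives the complex $L\ot(B\to I)^{\ot m}$, which is exact except at its last term. So $J^\bullet$ is the beginning of an injective resolution of $L\ot B^{\ot m}$, and
\[
H^k(\Sigma,\cG(L'))=\Ext^k(L',L\ot B^{\ot m}).
\]
By naturality, the image of $\kappa(\xi)$ in this space is $\pm u\circ\xi$. Since $u:L\to L\ot B^{\ot m}$ is a split monomorphism, $\kappa$ is injective.

\smallbreak\noindent\emph{Step 3: the bounds.}
By Lemma \ref{lem:pure} (b), $\mathcal Hom(\Phi(L),\Phi(L'))$ is pure of weight $0$. Its monodromy along the fibers of $\overline X\to\mathbb P^{m-1}$ is trivial, as $\theta_L=\theta_{L'}$. By Theorem \ref{thm:weights} (d), a weight $w$ of $\Ext^k(L',L)$ satisfies $w\le k+1$, and $w\geq1$ if $k=1$.

The argument used only Lemma \ref{lem:pure} (b) and Proposition \ref{pro:socle}. Both are inherited by $\cZ_0^{\boxtimes r}$, with the object $V^{\boxtimes r}$ and the exponent $ra$. Applied to $\xi^{\boxtimes r}$, it gives $rw\le rk+1$ for all $r$. Hence $w\le k$.
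\end{proof}

\section{Cohomology of Koszul braided categories}\label{sec:alg}

\begin{theorem}\label{thm:alg}
Let $\cB$ be a braided finite tensor category which, as an abelian category, is the category of modules over a Koszul algebra $R$. Then $\cB$ satisfies {\rm(fg)}, and its odd cohomology vanishes.
\end{theorem}

We take $R$ basic. Let $L=R_0$ be the sum of the simple objects and $E=\Ext^*(L,L)$. This is the quadratic dual of $R$. It is generated by $E^0$ and $E^1$, and it has finite global dimension because $\dim R<\infty$ \cite{BGS}. If $e\in E^0$ is the idempotent of $\one$, then $\rH^*=\rH^*(\cB)=eEe$. The map $z\mapsto z\ot\id_L$ sends $\rH^*$ to the graded center of $E$.

We use $\Z/2$-graded right $E$-modules. We call a module \emph{nilpotent} if a power of $E^{>0}$ kills it.

\begin{lem}\label{lem:PI}
A finitely generated $\Z$-graded $E$-module of infinite dimension has a finite-dimensional quotient which is not nilpotent.
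\end{lem}

\begin{proof}
We have $E=\Ext^*(\one,D)$ for the algebra $D=L\ot L^*$. By naturality of the braiding, a product $\xi_{\sigma(1)}\cdots\xi_{\sigma(r)}$ of even classes is the image of $\xi_1\ot\dots\ot\xi_r$ under a morphism $D^{\ot r}\to D$ that depends only on $\sigma$. For large $r$ these $r!$ morphisms are linearly dependent. So the even part of $E$ satisfies a polynomial identity, and so does its finite extension $E$.

We use three facts on finitely generated PI algebras \cite[Chapter 6]{Ro}. Every ideal contains a product of its minimal primes. Prime ideals satisfy the ascending chain condition. In a prime algebra, every nonzero ideal meets the center.

By Zorn's lemma, the module has an infinite-dimensional graded quotient $J$ whose nonzero graded submodules have finite codimension. Choose a graded prime $\mathfrak p$, maximal among those that kill a nonzero graded submodule $J'\subset J$. Then $\mathfrak p$ is the annihilator of every nonzero graded submodule of $J'$. As $J'$ is finitely generated, $E/\mathfrak p$ is infinite-dimensional. So it has a nonzero central element $b$ of positive even degree. This element acts injectively on $J'$, hence $J'$ is free of finite rank over $\C[b]$. The module $J/J'(b-1)$ is as required.
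\end{proof}

\begin{lem}\label{lem:acyclic}
If $S$ is a finite-dimensional simple $E$-module which is not nilpotent, then $\Ext^*_E(E^0,S)=0$.
\end{lem}

\begin{proof}
Let $\cK$ be the homotopy category of $2$-periodic complexes of projective objects of $\cB$. It has finite-dimensional spaces of morphisms and split idempotents. The category $D^b(\cB)$ acts on it by tensor product. Let $P=S\ot_{R_0}R^*\in\cK$, with the Koszul differential. Then $\Hom^*(L,P)=S$ as $E$-modules. An endomorphism of $P$ acts on the socle $S$ by a scalar, so $\End P$ is local. The complex $S\ot_{R_0}R$ computes $\Ext_E^*(E^0,S)$, and the equivalence $-\ot_RR^*$ takes it to $P$. So we must show that $P$ is acyclic. Let $\overline\cK$ be the Verdier quotient of $\cK$ by the acyclic complexes.

For $\xi\in E^{>0}$, the endomorphism $\xi\ot\id$ of $L\ot P$ is zero on homology. An idempotent which is zero on homology has acyclic image. So the image of $E^{>0}$ in $\End^*_{\overline\cK}(L\ot P)$ is a finite-dimensional algebra without nonzero even idempotents. Hence $E^{n_0}\ot\id_P=0$ in $\overline\cK$ for some $n_0$.

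Consider the minimal resolution of $\one$, given by exact sequences
\[
0\to\Omega^{i+1}\to Q_i\to\Omega^i\to0,\qquad\Omega^0=\one .
\]
Let $F^p\Omega^i$ be the part of $\Omega^i$ of degree $\geq i+p$. By Koszulity, $F^0\Omega^i=\Omega^i$ and $F^\ell\Omega^i=0$, where $\ell$ is the Loewy length of $R$. Let $F^pQ_i$ be the sum of the part of degree $>i+p$ and an $R_0$-complement of $\Omega^{i+1}$ in degree $i+p$. The sequences remain exact on each $F^p$. So the connecting maps lift to compatible maps $F^p\Omega^i\to F^p\Omega^{i+1}[1]$, which on the semisimple quotients $F^p/F^{p+1}$ are matrices over $E^1$.

After tensoring with $P$ and passing to $\overline\cK$, a composite of $n_0$ connecting maps therefore takes $F^p$ into $F^{p+1}$. Thus $P\to\Omega^n[n]\ot P$ is zero in $\overline\cK$ for $n=\ell n_0$. In other words, $Q\ot P\to P$ has a section in $\overline\cK$, where $Q$ is the complex $Q_{n-1}\to\dots\to Q_0$.

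The tensor product of a projective object and an acyclic complex is contractible. By duality, there are no nonzero maps from acyclic complexes to $Q\ot P$. So the section is a morphism of $\cK$. The composite $P\to Q\ot P\to P$ is the identity on homology. If $P$ is not acyclic, this composite is not nilpotent, hence it is invertible. Then $S$ is a summand of $\Hom^*(Q^*\ot L,P)$. But $E^i$ acts there by zero for large $i$, since $Q^*\ot L$ is a bounded complex of projectives. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Suppose that $M=eE/\rH^{>0}E$ is infinite-dimensional. By Lemma \ref{lem:PI}, it has a non-nilpotent quotient $S$ of minimal finite dimension. If $S'\subset S$ is simple, then $S/S'$ is nilpotent and $S'$ is not. By Lemma \ref{lem:acyclic}, $S'$ is a summand, so $S=S'$. Let $v\in S$ be the image of $e$. As $vE^{>0}e=0$, the submodule $vE^{>0}$ is proper, hence zero. Then $S$ is nilpotent, a contradiction.

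So $eE=\Ext^*(L,\one)$ is finitely generated over $\rH^*$. Hence so is the ideal $\rH^{>0}=eE\cdot E^1e$, and (fg) follows.

Now $E$ is a finite module over a polynomial subalgebra $T\subset\rH^*$ with generators of even degree. We argue as for homologically homogeneous rings \cite{SZ}. Let $e'\in E^0$ be a primitive idempotent. As in Lemma \ref{lem:acyclic}, the equivalence $-\ot_RR^*$ takes the complex computing $\Ext^*_E(E^0,e'E)$ to the minimal injective resolution of a simple object. So this space is one-dimensional. For $D=\RHom_T(e'E,T)$ we have
\[
E^0\ot_E^{\mathbb L}D\simeq\RHom_T\big(\RHom_E(E^0,e'E),T\big),
\]
which is one-dimensional too. Thus $D$ is a shift of a projective $E$-module. So $e'E$ is either torsion over $T$, or free over $T$ with projective dual. The second case holds for $e'=e$, and hence $\rH^*$ is torsion-free over $T$.

Let $T'$ be the fraction field of $T$. The finite-dimensional $T'$-algebra $E\ot_TT'$ is self-injective and has finite global dimension. So it is semisimple, and so is its corner $\rH^*\ot_TT'$. A class of odd degree generates an ideal of square zero in this corner. Therefore it vanishes.
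\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Modular categories}

\begin{pro}\label{pro:modular}
A modular finite tensor category satisfies {\rm(fg)} and has no odd cohomology.
\end{pro}

\begin{proof}
Choose $V$ as in Lemma \ref{lem:V} (a), and let $\cZ$ be the tensor subcategory that it generates. By the Perron--Frobenius theorem, the powers of $V$ suffice to generate. Thus $(\cZ,V)$ is admissible. The subcategory $\cZ$ contains the projective covers of its objects, and hence the minimal resolution of $\one$. So it is enough to treat $\cZ$.

By Theorems \ref{thm:koszul} and \ref{thm:alg}, the statement holds for $\cZ_0$. Let $\mathcal A$ and the lattice $\one_O$ be as in Proposition \ref{pro:Z0} (b). The algebra $\rH_O^*=\Ext^*_{\mathcal A}(\one_O,\one_O)$ is computed by a complex of finite free $O$-modules whose reduction has no odd cohomology. So $\rH^*_O$ is free over $O$ and concentrated in even degrees, and it reduces to $\rH^*(\cZ_0)$.

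Given $X\in\cZ$, choose an $\mathcal A$-lattice $X_O$ in $X\ot K$, with reduction $X_0$. The reduction of $\Ext^*_{\mathcal A}(\one_O,X_O)$ is a submodule of the noetherian module $\Ext^*_{\cZ_0}(\one,X_0)$. By Nakayama's lemma in each degree, $\rH_O^*$ is a finitely generated $O$-algebra and $\Ext^*_{\mathcal A}(\one_O,X_O)$ is a finitely generated module over it. Tensoring with $K$ finishes the proof.
\end{proof}

\subsection{Proof of Main Theorem 1}
We use that (fg) passes from $\mathcal D$ to $\mathcal D'$ if there is a surjective tensor functor $\mathcal D\to\mathcal D'$ \cite[\S3]{NP}. This applies to the forgetful functor of a Drinfeld center.

The center $\cB_1$ of $\cC$ is braided and unimodular \cite[\S8.10]{EGNO}. Its two Drinfeld isomorphisms give a natural automorphism $\tau$ of the identity, which is the square of any ribbon twist. The pairs $(X,\vartheta)$ with $X\in\cB_1$ and $\vartheta^2=\tau_X$ form a finite ribbon category $\cB_2$, the ribbon extension of $\cB_1$, cf. \cite{RT}. The element $\tau$ has a square root in the finite-dimensional algebra $\End(\id)$. So $\cB_2\simeq\cB_1\oplus\cB_1$ as abelian categories. In particular $\cB_2$ is unimodular and $\rH^*(\cB_2)=\rH^*(\cB_1)$.

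A unimodular finite ribbon category is spherical \cite{SS}, so the center $\cB_3$ of $\cB_2$ is modular \cite{S2}. The forgetful functors $\cB_3\to\cB_2\to\cB_1\to\cC$ are surjective, and Proposition \ref{pro:modular} applies to $\cB_3$.\qed

\subsection{Proof of Main Theorem 2}
Apply the same construction to $\cC=\cB$. The forgetful functor from the center of a braided category has a section. Hence $\rH^*(\cB)$ is a retract of $\rH^*(\cB_1)=\rH^*(\cB_2)$, which is a retract of $\rH^*(\cB_3)$. The latter has no odd part by Proposition \ref{pro:modular}.\qed

\subsection{Deformations of Hopf algebras}

\begin{cor}\label{cor:def}
\begin{enumerate}
\item Every first order bialgebra deformation of a finite-dimensional Hopf algebra over $\ku$ is equivalent to the sum of an infinitesimal cocycle deformation and an infinitesimal twist.
\item In each dimension there are finitely many quasitriangular Hopf algebras, in particular finitely many Drinfeld doubles, up to twisting and isomorphism of Hopf algebras.
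\end{enumerate}
\end{cor}

\begin{proof}
Let $C^{p,q}\subset\Hom(H^{\ot p},H^{\ot q})$, $p,q\geq0$, be the normalized Gerstenhaber--Schack complex. Its cohomology is $\Ext^*_{D(H)}(\ku,\ku)$ \cite{Ta}, which vanishes in degree $3$ by Main Theorem 2.

(a) A first order deformation is a cocycle in $C^{2,1}\oplus C^{1,2}$. So it is the coboundary of some $(\sigma,f,J)\in C^{2,0}\oplus C^{1,1}\oplus C^{0,2}$. The vanishing of the components in $C^{3,0}$ and $C^{0,3}$ says that $\sigma$ is an infinitesimal $2$-cocycle and $J$ an infinitesimal twist.

(b) The subcomplex $q\geq1$ governs the deformations of $H$ as a quasi-bialgebra, up to twists and isomorphisms. The quotient complex computes $\Ext_H^*(\ku,\ku)$, and the projection induces the restriction from $D(H)$ to $H$. If $H$ is quasitriangular, this restriction is onto. So the third cohomology of the subcomplex vanishes.

Consider the scheme of quasi-bialgebra structures on the vector space $H$, with the given unit and counit. Twists and changes of basis form a smooth variety, which maps to this scheme by acting on $H$. We have shown that this map is onto on tangent spaces. Hence the class of $H$ contains a neighborhood of $H$. The scheme is noetherian, so finitely many such classes cover all quasitriangular Hopf algebras.
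\end{proof}

\section*{Appendix: on weights}

We prove Theorem \ref{thm:weights}. For Hodge structures and motives, constructions of this kind appear in \cite{Ha,DE,JT}. We need twistor structures because our local systems are not known in advance to come from Hodge theory.

Let $\MTM(X)$ be the category of tame algebraic mixed twistor $\mathcal D$-modules on $X$ which are quasi-unipotent, that is, whose KMS-spectrum lies in $\mathbb Q\times\{0\}$. We use the following results \cite{Si,Sa,M1,M2}.
\begin{itemize}
\item There is an exact faithful functor $\Xi$ from $\MTM(X)$ to perverse sheaves. The category $\MTM(\mathrm{pt})$ is Tannakian with fiber functor $\Xi$. Objects have a weight filtration. Pure objects and their images under $\Xi$ are semisimple. Every simple perverse sheaf with quasi-unipotent monodromy comes from a pure object.
\item The six operations exist on $D^b\MTM$. They and the nearby cycles commute with $\Xi$. The functors $f_!,f^*$ do not raise weights, and $f_*,f^!$ do not lower them. Tensor products and pull-backs of pure variations are pure. On the nearby cycles of a pure variation, the weight filtration is the monodromy filtration.
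\end{itemize}

Let $G$ be the Tannakian group of $\MTM(\mathrm{pt})$. Choose a cocharacter of $G$ splitting the weight filtration. The algebra $\cO$ of functions on $G$ is an injective ind-object of $\MTM(\mathrm{pt})$, and $\Hom(\one,-\ot\cO)=\Xi$. By adjunction, for $M,M'\in\MTM(X)$,
\[
\Ext^i_\cO(M\ot\cO,M'\ot\cO)=\Ext^i(M,M'\ot\cO)=\Hom_{D^b_c(X)}(\Xi M,\Xi M'[i]).
\]
Hence $M\mapsto\Xi M\ot_\cO\C$ identifies the iterated extensions of such free $\cO$-modules with the quasi-unipotent perverse sheaves. It also identifies their bounded derived category with the corresponding full subcategory of $D^b_c(X)$.

The group $G(\C)$ acts on $\cO$ by translations, and therefore on these categories. Every $\MTM(\mathrm{pt})$-linear functor or natural transformation extends to $\cO$-modules, and so it is equivariant. The objects $\Xi M$ are equivariant. Every object is a quotient of some $\Xi M$ with the same simple constituents: take for $M$ a subobject of finite length that generates the corresponding $\cO$-module.

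(a) Restrict the action to local systems and to the chosen cocharacter. Tensor products, pull-backs and nearby cycles are equivariant. Hence so are the fiber functors at ordinary and tangential base points. This gives $\Theta$. Each local system $\Xi M$ is $\Z$-graded, by the weights of its fibers. Since every local system is a quotient of one of these, $\Theta$ is algebraic. On nearby cycles the semisimple part of the monodromy has weight $0$ and the logarithm of the unipotent part has weight $-2$. This gives the action on $\pi(\C^*)$.

(d) The action commutes with restriction to open sets, hence with $Rj_*$. It commutes with stalks, so it preserves the ordinary $t$-structure, and it fixes the constant sheaf. A graded local system is $\Theta_s$-equivariant, and the first assertion follows.

Let $\bV=\Xi M$ with $M$ a pure variation of weight $0$. Then $H^1(\overline X,j_*\bV)\subset H^1(X,\bV)$, which has weights $\geq1$. The sheaf $j_*\bV$ is the lowest cohomology sheaf of the intermediate extension, so it has weights $\le0$ on each stratum. If $\overline X$ is projective, filtering by strata shows that $H^k$ has weights $\le k$. The Gysin sequence of a $\C^*$-bundle then gives the bound $k+1$.

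(b), (c) The socle of a graded local system is graded. A semisimple graded local system has the form $\bigoplus\Xi M_i\ot D_i$, where the $M_i$ are simple pure variations of weight $0$ and the $D_i$ are graded vector spaces. Define its weights to be the degrees occurring in the $D_i$. Since $H^1$ of a pure variation of weight $0$ has weights $\geq1$, a graded extension of a system of weight $w'$ by one of weight $w$ splits unless $w<w'$. So there is a unique weight filtration with semisimple pure quotients, and it is exact. A pure graded system is a shift of a sum of systems $\Xi M_i$. The remaining assertions therefore follow from those for pure variations.\qed

\end{document}
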